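\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\newcommand{\Prf}{\noindent\textbf{Proof.\ }}
\renewcommand{\qed}{\hfill$\blacksquare$\medskip}
\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\sot}{\textsc{sot}}
\newcommand{\wot}{\textsc{wot}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
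\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\renewcommand{\H}{\mathcal{H}}
\renewcommand{\P}{\mathcal{P}}
\renewcommand{\S}{\mathcal{S}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\Alg}{\operatorname{Alg}}
\newcommand{\Lat}{\operatorname{Lat}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Uniform Dual Algebras]{Vector Functionals and a Distance Formula\\ for Uniform Dual Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{47L45, 47A15, 47A13}

\begin{abstract}
Let $\fA$ be a weak-$*$ closed unital algebra of operators on Hilbert
space whose norm is equivalent to the spectral radius. We show that every
weak-$*$ continuous functional on $\fA$ is a vector functional, that $\fA$
is reflexive, and that $\fA$ is hyper-reflexive with a constant depending
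only on the constant of equivalence. No dilation is assumed, and the number
of generators is arbitrary. In particular, a commuting $n$-tuple with an
isometric weak-$*$ continuous $H^\infty$ functional calculus on the polydisk
or the ball is hyper-reflexive. This extends the theorems of Bercovici,
Chevreau and Brown--Chevreau to several variables, and adds a distance
formula in one variable. The method has a parallel in the distinction
between absolutely continuous and singular functionals on a free semigroup
algebra. The distance formula rests on a Kaplansky density theorem for
ultraproducts.
\end{abstract}
\maketitle

Scott Brown \cite{Br} found invariant subspaces for subnormal operators by
writing certain weak-$*$ continuous functionals in the form
$A \mapsto \ip{Ax,y}$. Olin and Thomson \cite{OT} used his method to prove
that these operators are reflexive. For contractions, the theory culminated
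in two results about the class $\bA$ of absolutely continuous contractions
with an isometric $H^\infty$ functional calculus. Bercovici \cite{Ber88} and
Chevreau \cite{Ch} showed that every weak-$*$ continuous functional on the
algebra generated by such an operator is a vector functional. Brown and
Chevreau \cite{BC} showed that the algebra is reflexive. Ambrozie and
M\"uller \cite{AM1} and R\'ejasse \cite{Re} carried parts of this theory over
to polynomially bounded operators.

In these results, the algebra is weak-$*$ closed and its norm is
controlled by the spectral radius. When the two are equal, one speaks of a
\textit{uniform dual algebra}; see Cassier \cite{Ca}. The problem that we
address is whether this property alone forces the algebra to be reflexive.
The basic test case is a commuting $n$-tuple of contractions with an
isometric $H^\infty(\bD^n)$ functional calculus.

There are many partial answers in several variables. McCarthy \cite{Mc},
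Bercovici \cite{Ber96} and Eschmeier \cite{E99,E06} prove reflexivity for
various tuples with a normal extension. In particular, \cite{E99} treats
subnormal tuples with an isometric functional calculus on the ball.
Invariant subspaces are obtained in \cite{E97,AM2} from a dominating Taylor
spectrum together with a dilation or a stability condition. As far as we
know, all of the published results use some additional structure of this
kind. Dilations need not exist, even when von Neumann's inequality holds
\cite{Pa}, and a polynomially bounded operator need not be similar to a
contraction \cite{Pi}.

Less is known about hyper-reflexivity, which asks that the invariant
subspaces control the distance to the algebra. It holds for the unilateral
shift \cite{D}, for quasinormal operators \cite{KP}, for algebras with
property $X_{0,1}$ \cite{Ber98} and for row isometries \cite{FK}. We have
not found it in the literature even for the class $\bA$.

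Related ideas appear in the work of Davidson, Li and Pitts \cite{DLP} on the
non-commutative disk algebra. They classify a functional by its behaviour on
the powers of the ideal spanned by the non-empty words. It is absolutely
continuous if its norm on these ideals tends to $0$, and singular if no norm
is lost. They obtain hyper-reflexivity by perturbing a vector along the range
of an intertwining map. They also show that a Kaplansky density theorem with
a constant implies one with constant $1$.

A general uniform algebra has no distinguished ideal. We let the ideal
vary with the functional, and use the one generated by an element $A$ at
which the functional attains its norm. Relative to this ideal, the
functional behaves like a singular one. Now suppose that the functional is
the error in an approximation by a vector functional $[x\otimes y]$. Either
a small movement of $x$ and $y$ reduces the error, or these two vectors are
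nearly absolutely continuous relative to $A$. In the second case, a
correction taken from the ranges of the intertwiners $A$ and $A^*$ hardly
interacts with $x$ and $y$. This alternative replaces the vanishing
conditions of Brown's method. We borrow the idea of perturbing along intertwiners from \cite{DLP}, but
none of its theorems are needed.

The outcome is a complete answer to the problem. If $\fA$ is a weak-$*$
closed unital algebra on Hilbert space and $\|A\| \le M r(A)$ for all
$A\in\fA$, then every weak-$*$ continuous functional on $\fA$ is a vector
functional (Theorem~\ref{T:factor}), $\fA$ is reflexive
(Theorem~\ref{T:reflexive}), and $\fA$ is hyper-reflexive with a constant
depending only on $M$ (Theorem~\ref{T:hyper}). The last section applies this
to functional calculi.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{S:prelim}

This section fixes notation and records two standard variational tools.
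Hilbert spaces are complex, and need not be separable. A \textit{dual
algebra} is a weak-$*$ closed subalgebra of $\B(\H)$ containing $I$. The
spectral radius of $A$ is denoted by $r(A)$.

\begin{defn}
Let $M\ge1$. An operator algebra $\fA$ is \textit{$M$-uniform} if
$\|A\|\le M r(A)$ for all $A\in\fA$. We write
$\fA_1=\{A\in\fA : r(A)\le1\}$.
\end{defn}

An $M$-uniform dual algebra is commutative, by a well known argument
\cite{HZ}. Indeed, for $A,B\in\fA$, the entire function $e^{-zB}Ae^{zB}$ is
bounded by $Mr(A)$, and so it is constant. Thus $r$ is a submultiplicative
norm on $\fA$. Its unit ball $\fA_1$ consists of those $A\in\fA$ with
$\|A^k\|\le M$ for all $k$. This set is bounded, convex and \sot-closed, and
hence it is weak-$*$ compact.

More generally, consider a weak-$*$ closed subspace $\fE\subset\B(\H)$
together with an equivalent norm whose closed unit ball $\fE_1$ is weak-$*$
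compact. On an $M$-uniform dual algebra, this norm will always be $r$. Give
the space $\fE_*$ of weak-$*$ continuous functionals the norm
\[
 \tn{\psi}=\max\{|\psi(B)| : B\in\fE_1\}.
\]
Say that $A$ \textit{norms} $\psi$ if $A\in\fE_1$ and $\psi(A)=\tn\psi$.
The vector functional $B\mapsto\ip{Bx,y}$ on $\fE$ is denoted by
$[x\otimes y]$. Since $\fE_1$ is the unit ball of the dual of $\fE_*$, the
Hahn--Banach Theorem shows that
\begin{equation}\label{e:dist}
 \inf_{\chi\in\D}\tn{\psi-\chi}
 =\sup_{B\in\fE_1}\Big(\re\psi(B)-\sup_{\chi\in\D}\re\chi(B)\Big)
\end{equation}
for every non-empty convex set $\D\subset\fE_*$.

The first tool is the ordering principle of Bishop--Phelps, Br{\o}ndsted and
Ekeland; see \cite{Ek}.

\begin{lem}\label{L:order}
Let $(Z,d)$ be a complete metric space, and let $f:Z\to[0,\infty)$. Let
$\preceq$ be a partial order on $Z$ such that the sets
$\{z' : z'\preceq z\}$ are closed, and $z'\preceq z$ implies that
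$d(z,z')\le f(z)-f(z')$. Then there is a minimal point below any given point.
\end{lem}

\Prf
Starting from $z_0$, choose $z_{k+1}\preceq z_k$ so that $f(z_{k+1})$ is
within $2^{-k}$ of the infimum of $f$ on $\{z : z\preceq z_k\}$. These closed
sets decrease, and their diameters tend to $0$. Their unique common point
is minimal.
\qed

The second is the usual description of the directional derivatives of a norm.

\begin{lem}\label{L:alt}
Let $0\ne\psi\in\fE_*$, and let $\D\subset\fE_*$ be convex. Then one of the
following holds.
\begin{enumerate}
\item[(a)] There are $\chi\in\D$ and $\eta>0$ so that
$\tn{\psi-t\chi}\le\tn\psi-(1+\eta)t$ for all small $t>0$.
\item[(b)] There is an $A$ which norms $\psi$ so that $\re\chi(A)\le1$ for
all $\chi\in\D$.
\end{enumerate}
\end{lem}

\Prf
The set $\F$ of elements which norm $\psi$ is convex and weak-$*$ compact.
If (b) fails, there are $\chi_1,\dots,\chi_m\in\D$ such that the image of
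$\F$ under $(\re\chi_1,\dots,\re\chi_m)$ misses $(-\infty,1]^m$. Separating
these two sets in $\bR^m$ yields a convex combination $\chi$ of the $\chi_i$
and an $\eta>0$ with $\re\chi>1+\eta$ on $\F$. Let $A_t$ norm $\psi-t\chi$.
As $t\to0$, every weak-$*$ cluster point of $A_t$ lies in $\F$. So for small
$t$,
\[
 \tn{\psi-t\chi}=\re\psi(A_t)-t\re\chi(A_t)\le\tn\psi-(1+\eta)t .
\]
Thus (a) holds.
\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Norming elements and absolute continuity}\label{S:norming}

In \cite[Proposition~5.8]{DLP}, a state which has norm one on the
distinguished ideal is shown to have norm one on all of its powers. The
reason is that $\phi(A)=\|A\|=1$ forces $\phi(A^k)=1$. Here is an analogous
observation for an arbitrary functional on a uniform algebra.

\begin{lem}\label{L:measure}
Let $\fE$ be a subspace of a commutative unital Banach algebra, and let
$\psi$ be a functional on $\fE$ with $|\psi(B)|\le r(B)$ for all $B\in\fE$.
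\begin{enumerate}
\item[i)] If $A\in\fE$ and $\psi(A)=r(A)=1$, then $|\psi(B)|\le r(A^kB)$ for
all $B\in\fE$ and $k\ge1$.
\item[ii)] Let $F,F_1,\dots,F_{2k-1}\in\fE$ have spectral radius at most $1$,
and suppose that
\[
 F_1\cdots F_k=F\,F_{k+1}\cdots F_{2k-1}.
\]
If $\re\psi(F_i)\ge1-\kappa$ for each $i$, then
$|1-\psi(F)|\le(2k-1)\sqrt{2\kappa}$.
\end{enumerate}
\end{lem}

\Prf
By the Hahn--Banach and Riesz theorems, $\psi(B)=\int \hat B w\,d\mu$, where
$\mu$ is a probability measure on the maximal ideal space and $|w|\le1$. In
(i), we must have $|\hat A|=1$ a.e., and the estimate follows.

In (ii), the functions $f=w\hat F$ and $f_i=w\hat F_i$ are bounded by $1$,
and satisfy the same identity as $F$ and $F_i$. Hence
\[
 |1-f|\le|1-f_1\cdots f_k|+|1-f_{k+1}\cdots f_{2k-1}|\le\sum_i|1-f_i| .
\]
Now integrate, using $\int|1-f_i|^2d\mu\le2-2\re\psi(F_i)\le2\kappa$.
\qed

Consequently a functional can be moved onto any power of the ideal generated
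by its norming element at no cost in norm. This is our substitute for
singularity.

\begin{prop}\label{P:divide}
Let $\fA$ be an $M$-uniform dual algebra, and suppose that $A$ norms
$\psi\in\fA_*$. For every $k\ge1$ and $\kappa>0$, there is a $\rho\in\fA_*$
with $\tn\rho\le\tn\psi$ and $\tn{\psi-\rho(A^k\,\cdot\,)}\le\kappa$.
\end{prop}

\Prf
We may assume that $\tn\psi=1$. Let
$\D=\{\rho(A^k\,\cdot\,) : \tn\rho\le1\}$. For $B\in\fA$,
Lemma~\ref{L:measure}(i) gives
$\sup_{\chi\in\D}\re\chi(B)=r(A^kB)\ge|\psi(B)|$. So $\psi$ lies in the
closure of $\D$ by \eqref{e:dist}.
\qed

\begin{cor}\label{C:square}
Let $\fA$ be an $M$-uniform dual algebra, let $\tn\psi=1$ and let
$\kappa>0$. There is a $\rho\in\fA_*$ with $\tn\rho\le1$ such that
$|1-\rho(B^2)|\le6\sqrt\kappa$ whenever $B\in\fA_1$ and
$\re\psi(B)\ge1-\kappa$.
\end{cor}

\Prf
Let $A$ norm $\psi$, and take $\rho$ from the proposition with $k=1$. Then
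$\rho(AB)$ and $\rho(A^2)$ have real part at least $1-2\kappa$. Apply
Lemma~\ref{L:measure}(ii) to the identity $(AB)(AB)=B^2A^2$.
\qed

Following \cite[Proposition~2.2]{DLP}, think of a vector $x$ as
\textit{absolutely continuous relative to} $A\in\fA_1$ if the functionals
$[x\otimes y](A^k\,\cdot\,)$ tend to $0$ in norm, uniformly for $\|y\|\le1$.
This just says that $A^kx\to0$. The next lemma shows that a vector which is
far from having this property supports a functional normed by $A$.

\begin{lem}\label{L:persist}
Let $\fA$ be an $M$-uniform dual algebra, and let $A\in\fA_1$. If
$m=\limsup_k\|A^kx\|>0$, then there is a vector $v$ with
\[
 \|v\|\le M/m,\qquad \tn{[x\otimes v]}\le1,\qquad \ip{Ax,v}\ge1 .
\]
Likewise if $m=\limsup_k\|A^{*k}y\|>0$, there is a vector $u$ with
$\|u\|\le M/m$, $\tn{[u\otimes y]}\le1$ and $\ip{Au,y}\ge1$.
\end{lem}

\Prf
Let $B\in\fA$ with $r(B)<1$. Then $B^kx\to0$, and
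\[
 \|A^kx-B^kx\|=\Big\|\sum_{i=0}^{k-1}A^{k-1-i}B^i(A-B)x\Big\|
 \le\frac{M\|Ax-Bx\|}{1-r(B)} .
\]
Therefore $r(B)+\frac Mm\|Ax-Bx\|\ge1$. This is trivially true when
$r(B)\ge1$ as well. So the seminorm
\[
 \nu(\xi)=\inf_{B\in\fA}\Big(r(B)+\frac Mm\|\xi-Bx\|\Big)
\]
on $\H$ satisfies $\nu(Ax)\ge1$. By the Hahn--Banach Theorem, there is a
vector $v$ with $\ip{Ax,v}=\nu(Ax)$ and $|\ip{\xi,v}|\le\nu(\xi)$ for all
$\xi$. It has the required properties. For the second statement, apply the
first to the algebra of adjoints.
\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Vector functionals}\label{S:vector}

Brown's method begins with an approximate factorization, which is usually
built from approximate eigenvectors or from a function model. We have
neither. Instead we show that if each vector is nearly annihilated by some
member of a commuting convex set, then the products of three members cannot
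be separated from $0$. The proof combines two familiar devices, an energy
increment argument and the decoupling of a Gaussian chaos by rotation.

\begin{lem}\label{L:gauss}
For each $0<\gamma\le1$, there is a $\delta>0$ with the following property.
Let $\C\subset\B(\H)$ be a non-empty convex set of contractions with
$\|CC'-C'C\|\le\delta$ for $C,C'\in\C$. Suppose that $\rho\in\B(\H)_*$
satisfies $\|\rho\|\le1$ and
\[
 \re\rho(CC'C'')\ge\gamma\quad\text{for all}\quad C,C',C''\in\C .
\]
Then there is a vector $g$ with $\|g\|\le1$ such that $\|Cg\|\ge\delta$ for
all $C\in\C$.
\end{lem}

\Prf
Set $\eta=\gamma/34$, fix an integer $n\ge\eta^{-2}$, and let
$\delta=\eta^n$. After truncating $\rho$, we may assume that
$\rho(T)=\sum_i\lambda_i\ip{Tu_i,v_i}$ is a finite sum, where $u_i,v_i$ are
unit vectors, $\lambda_i\ge0$ and $\sum\lambda_i\le1$, and that
$\re\rho(CC'C'')\ge33\eta$ on $\C$. Let $\xi_i$ be independent standard real
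Gaussian variables, and put
\[
 w=\sum_i\lambda_i^{1/2}\xi_iu_i\quad\text{and}\quad
 z=\sum_i\lambda_i^{1/2}\xi_iv_i .
\]
Then $\rho(T)=\bE\ip{Tw,z}$, and both $\bE\|w\|^2$ and $\bE\|z\|^2$ are at
most $1$. The seminorm $\nu(T)=(\bE\|T^*z\|^2)^{1/2}$ satisfies the
parallelogram law, and $\nu(T)\le\|T\|$.

Suppose that the conclusion fails. Then for $\|g\|\le1$ and $s\ge\delta$,
the convex set $\S(g,s)=\{C\in\C : \|Cg\|\le s\}$ is non-empty. Let
$m(g,s)\in[0,1]$ be the infimum of $\nu^2$ on this set. Starting with
$g_0=0$, choose vectors for as long as possible, with $j<n$, so that
\[
 \|g_{j+1}-g_j\|\le\eta^j/2\quad\text{and}\quad
 m(g_{j+1},\eta^{j+1})>m(g_j,\eta^j)+\eta^2 .
\]
All candidates for $g_{j+1}$ lie in the unit ball. As $n\eta^2\ge1$, we reach
some $j<n$ for which there is no such $g_{j+1}$. Write $g=g_j$ and
$s=\eta^j$, and note that $\eta s\ge\delta$.

For each $u$ in the unit ball of $\H$, we may now select
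\[
 C_u\in\S(g+\tfrac s2u,\eta s)\subset\S(g,s)
 \quad\text{with}\quad \nu(C_u)^2\le m(g,s)+2\eta^2 .
\]
Since $(C_u+C_0)/2$ belongs to $\S(g,s)$, the parallelogram law gives
$\nu(C_u-C_0)^2\le8\eta^2$. Moreover
\[
 \tfrac s2\,C_0C_uu=C_0C_u(g+\tfrac s2u)-C_uC_0g+(C_uC_0-C_0C_u)g ,
\]
and each term on the right has norm at most $\eta s$. After scaling, we have
attached to every vector $x\in\H$ an operator $D_x\in\C$ such that
\begin{equation}\label{e:Dx}
 \|C_0D_xx\|\le6\eta\|x\|\quad\text{and}\quad\nu(D_x-C_0)\le3\eta .
\end{equation}

Define a real bilinear map $\Gamma:\H\times\H\to\ell^\infty(\C)$ by
$\Gamma(x,y)(C)=\ip{CC_0^2x,y}$. Write
\[
 CC_0^2x=C(C_0-D_x)C_0x+CD_xC_0x .
\]
The last term has norm at most $7\eta\|x\|$. Interchanging $C$ and $C_0-D_x$
in the first term costs at most $2\eta\|x\|$. Therefore
\[
 \|\Gamma(x,y)\|\le\|x\|\big(9\eta\|y\|+\|(C_0-D_x)^*y\|\big).
\]
Let $(w',z')$ be an independent copy of $(w,z)$. By \eqref{e:Dx}, we have
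$\bE\|\Gamma(x,z')\|\le12\eta\|x\|$ for each fixed $x$. Hence
$\bE\|\Gamma(w,z')\|\le12\eta$.

Set $w_\pm=(w\pm w')/\sqrt2$ and $z_\pm=(z\pm z')/\sqrt2$. The pairs
$(w_+,z_+)$ and $(w_-,z_-)$ are again independent copies of $(w,z)$, and
\[
 \Gamma(w,z)-\Gamma(w',z')=\Gamma(w_+,z_-)+\Gamma(w_-,z_+).
\]
So by Jensen's inequality, the mean $\Gamma_0=\bE\Gamma(w,z)$ satisfies
\begin{equation}\label{e:conc}
 \bE\|\Gamma(w,z)-\Gamma_0\|\le24\eta .
\end{equation}

On the other hand, fix $x,y\in\H$ and evaluate at $C=D_x$. We have
$\re\Gamma_0(D_x)=\re\rho(D_xC_0^2)\ge33\eta$, while
$\|D_xC_0^2x\|\le8\eta\|x\|$ by \eqref{e:Dx}. Thus
\[
 \|\Gamma(x,y)-\Gamma_0\|\ge33\eta-8\eta\|x\|\,\|y\| .
\]
So the left side of \eqref{e:conc} is at least $25\eta$, a contradiction.
Notice that $D_x$ was used only for fixed $x$, so that no measurable
selection is required.
\qed

For the distance formula, we will need to factor functionals on spaces which
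are only close to being uniform algebras. The following definition isolates
what is used.

\begin{defn}\label{D:adm}
Let $\fE$ and $\fE_1$ be as in Section~\ref{S:prelim}. For $\tn\psi=1$, let
\[
 \F_\psi=\{D\in\fE_1 : \re\psi(D)\ge1-10^{-3}\}.
\]
Say that $\fE$ is \textit{$(M,\ep)$-admissible} if
\begin{enumerate}
\item $\|A\|\le M$ and $\|AB-BA\|\le\ep$ for all $A,B\in\fE_1$; and
\item whenever $\tn\psi=1$ and $A$ norms $\psi$, there is a
$\rho\in\B(\H)_*$ with $\|\rho\|\le M$ such that $\re\rho(C_1C_2C_3)\ge1/2$
for all $C_1,C_2,C_3\in A\F_\psi A$.
\end{enumerate}
\end{defn}

\begin{lem}\label{L:adm}
An $M$-uniform dual algebra is $(2M,0)$-admissible.
\end{lem}

\Prf
Only (2) needs proof. Take $\rho$ from Proposition~\ref{P:divide} with $k=8$
and $\kappa=10^{-3}$. Then $\re\rho(A^8D)\ge1-2\kappa$ for all
$D\in\F_\psi$, including $D=A$. For $D_i\in\F_\psi$ and $C_i=AD_iA$,
\begin{equation}\label{e:cube}
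 (A^8D_1)(A^8D_2)(A^8D_3)=(C_1C_2C_3)\,A^9A^9 .
\end{equation}
So $|1-\rho(C_1C_2C_3)|\le10\sqrt\kappa<1/2$ by Lemma~\ref{L:measure}(ii).
Finally $\|\rho\|\le\tn\rho\le1$, so $\rho$ has a weak-$*$ continuous
extension to $\B(\H)$ of norm at most $2$.
\qed

\begin{prop}\label{P:open}
For each $M\ge1$, there are $R\ge1$ and $\ep_0>0$ with the following
property. Let $\fE$ be $(M,\ep)$-admissible, where $0\le\ep\le\ep_0$. Given
$\phi\in\fE_*$ and $x_0,y_0\in\H$, there are vectors $x,y$ such that
\begin{align}
 \|x-x_0\|+\|y-y_0\|&\le R\,\tn{\phi-[x_0\otimes y_0]}^{1/2},\label{e:near}\\
 \tn{\phi-[x\otimes y]}^{1/2}&\le R\ep\,(\|x\|+\|y\|).\label{e:small}
\end{align}
\end{prop}

\Prf
Take $\delta$ from Lemma~\ref{L:gauss} for $\gamma=1/(2M^{10})$. We may
assume that $\delta\le10^{-3}$. Set $\ep_0=\delta/9$ and $R=20M/\delta$. Let
$e(x,y)=\tn{\phi-[x\otimes y]}$, and order $\H\times\H$ by declaring that
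$(x',y')\preceq(x,y)$ if
\[
 \|x'-x\|+\|y'-y\|\le R\big(e(x,y)^{1/2}-e(x',y')^{1/2}\big).
\]
By Lemma~\ref{L:order}, there is a minimal point $(x,y)$ below $(x_0,y_0)$.
It satisfies \eqref{e:near}. Suppose that \eqref{e:small} fails. Then
$e=e(x,y)>0$, and we write $\phi-[x\otimes y]=e\psi$. Apply
Lemma~\ref{L:alt} to $e\psi$ and
\[
 \D=\big\{[u\otimes y]+[x\otimes v] : \|u\|+\|v\|\le R/(2\sqrt e)\big\}.
\]

In case (a), we obtain $u,v$ with $e(x+tu,y+tv)\le e-t$ for small $t>0$,
because the remaining term $t^2[u\otimes v]$ is of second order. Since
$\sqrt e-\sqrt{e-t}\ge t/(2\sqrt e)$, the point $(x+tu,y+tv)$ is strictly
below $(x,y)$. This is impossible.

So (b) holds. That is, there is an $A$ which norms $\psi$ with
\begin{equation}\label{e:ac}
 \|Ax\|\le2\sqrt e/R\quad\text{and}\quad\|A^*y\|\le2\sqrt e/R .
\end{equation}
The convex set $\C=M^{-3}A\F_\psi A$ consists of contractions, and their
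commutators have norm at most $9\ep\le\delta$. Apply Lemma~\ref{L:gauss},
using the functional $\rho/M$ from Definition~\ref{D:adm}(2). We obtain $g$
with $\|g\|\le1$ and $\|ADAg\|\ge\delta$ for all $D\in\F_\psi$. Therefore
\[
 \re\psi(D)-\|ADAg\|\le1-\delta\quad\text{for all}\quad D\in\fE_1 .
\]
By \eqref{e:dist}, there is a vector $h$ with $\|h\|\le1$ and
$\tn{\psi-[Ag\otimes A^*h]}\le1-\delta/2$.

Set $x'=x+\sqrt e\,Ag$ and $y'=y+\sqrt e\,A^*h$. Since $A$ almost commutes
with $\fE_1$, the cross terms satisfy
\[
 \tn{[Ag\otimes y]}\le M\|A^*y\|+\ep\|y\|\quad\text{and}\quad
 \tn{[x\otimes A^*h]}\le M\|Ax\|+\ep\|x\| .
\]
By \eqref{e:ac} and the failure of \eqref{e:small}, their sum is at most
$5M\sqrt e/R=\delta\sqrt e/4$. Hence $e(x',y')\le(1-\delta/4)e$, and so
\[
 R\big(\sqrt e-e(x',y')^{1/2}\big)\ge R\delta\sqrt e/8\ge2M\sqrt e
 \ge\|x'-x\|+\|y'-y\| .
\]
Again this contradicts minimality.
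\qed

Taking $\ep=0$, we obtain the factorization theorem. It says that the map
$(x,y)\mapsto[x\otimes y]$ is uniformly open at every point, and we shall
make use of this away from the origin.

\begin{thm}\label{T:factor}
For each $M\ge1$, there is a constant $R\ge1$ with the following property.
Let $\fA$ be an $M$-uniform dual algebra. Given $\phi\in\fA_*$ and
$x_0,y_0\in\H$, there are vectors $x,y$ with
\[
 \phi=[x\otimes y]\quad\text{and}\quad
 \|x-x_0\|+\|y-y_0\|\le R\,\tn{\phi-[x_0\otimes y_0]}^{1/2}.
\]
In particular, one can arrange that $\|x\|\,\|y\|\le MR^2\|\phi\|$; so $\fA$
has property $\bA_1(MR^2)$.
\end{thm}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Reflexivity}\label{S:refl}

Throughout this section, $\fA$ is an $M$-uniform dual algebra and $R$ is the
constant of Theorem~\ref{T:factor}. An operator $X$ lies in $\Alg\Lat\fA$
precisely when $[x\otimes y]=0$ implies that $\ip{Xx,y}=0$. The main step is
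to make this implication quantitative. Theorem~\ref{T:factor} yields a
H\"older estimate with exponent $1/2$, and we shall repeatedly halve the
distance from the exponent to $1$.

\begin{prop}\label{P:lip}
There is a constant $L$, depending only on $M$, such that
\[
 |\ip{Xx,y}|\le L\|X\|\,\tn{[x\otimes y]}
 \quad\text{for all}\quad X\in\Alg\Lat\fA\text{ and }x,y\in\H .
\]
\end{prop}

\Prf
Assume that $\|X\|\le1$. Write $q(x,y)=\ip{Xx,y}$ and
$e(x,y)=\tn{[x\otimes y]}$, so that $e(x,y)\le M\|x\|\,\|y\|$. Fix the
constants
\[
 P=M^2R,\qquad\kappa=\frac1{512P^2},\qquad N=1+\frac{2\sqrt M}\kappa,
 \qquad\Lambda_0=8MP^2 .
\]
For $0<s\le1/2$ and $\Lambda\ge\Lambda_0$, let $H(s,\Lambda)$ be the
statement that
\[
 |q(x,y)|\le\Lambda\,e(x,y)^{1-s}\big(\|x\|\,\|y\|\big)^s
 \quad\text{for all}\quad x,y\in\H .
\]
By homogeneity, it is enough to check this for unit vectors.

Let $x,y$ be unit vectors and let $e=e(x,y)$. By Theorem~\ref{T:factor},
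there is a pair within distance $R\sqrt e$ of $(x,y)$ which represents the
zero functional, and $q$ vanishes there. So
$|q(x,y)|\le R\sqrt e+R^2e\le\Lambda_0\sqrt e$. Thus $H(1/2,\Lambda_0)$
holds. We claim that
\begin{equation}\label{e:boot}
 H(s,\Lambda)\ \text{ implies }\ H(s/2,\Lambda'),\quad\text{where}\quad
 \Lambda'=(2N/\kappa)^s\Lambda .
\end{equation}
Since $\frac12+\frac14+\dots=1$, iteration then proves the proposition with
$L=2N\Lambda_0/\kappa$.

Assume $H(s,\Lambda)$, and set $\alpha=1-s/2$. Write $e,q$ and $e',q'$ for
the values of our two functions at $(x,y)$ and $(x',y')$. Declare that
$(x',y')\preceq(x,y)$ if
\begin{equation}\label{e:order}
 \|x'-x\|+\|y'-y\|\le\frac2\kappa\big(\sqrt e-\sqrt{e'}\big)
 \quad\text{and}\quad|q'-q|\le\Lambda'\big(e^\alpha-(e')^\alpha\big).
\end{equation}
Given unit vectors $x_0,y_0$, Lemma~\ref{L:order} provides a minimal point
$(x,y)$ below $(x_0,y_0)$. At this point, $e\le M$ and $\|x\|,\|y\|\le N$. If
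$e=0$, then $q=0$; whence $|q(x_0,y_0)|\le\Lambda'e(x_0,y_0)^\alpha$ as
required. So suppose that $e>0$.

Let $K=\Lambda\big(N/(\kappa\sqrt e)\big)^s$. Let $\D$ be the convex set of
functionals $[u\otimes y]+[x\otimes v]$ for which
\begin{equation}\label{e:dirs}
 \|u\|+\|v\|\le\frac1{\kappa\sqrt e}\quad\text{and}\quad
 |q(u,y)+q(x,v)|\le K .
\end{equation}
Apply Lemma~\ref{L:alt} to $\D$ and $\psi=[x\otimes y]$.

In case (a), there are $u,v$ satisfying \eqref{e:dirs} so that
$(x',y')=(x-tu,y-tv)$ has $e'\le e-t$ for small $t>0$. The first inequality
of \eqref{e:order} follows as before. Also $|q'-q|\le Kt+O(t^2)$, while
concavity gives
\[
 \Lambda'\big(e^\alpha-(e')^\alpha\big)\ge\Lambda'\alpha e^{-s/2}t
 =2^s(1-\tfrac s2)Kt .
\]
As $2^s(1-\frac s2)>1$ for $0<s<1$, the second inequality holds for small
$t$ as well. This contradicts minimality.

So there is an $A$ which norms $\psi$ such that
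$\re(\ip{Au,y}+\ip{Ax,v})\le1$ whenever \eqref{e:dirs} holds. We show that
$x$ and $y$ are nearly absolutely continuous relative to $A$ and $A^*$.
Suppose that $\limsup_k\|A^kx\|\ge2M\kappa\sqrt e$. Then
Lemma~\ref{L:persist} yields $v$ with $\|v\|\le1/(2\kappa\sqrt e)$,
$e(x,v)\le1$ and $\ip{Ax,v}\ge1$. By $H(s,\Lambda)$, we have
$|q(x,v)|\le2^{-s}K$. Thus the pair $(0,2^sv)$ satisfies \eqref{e:dirs},
although $\ip{Ax,2^sv}>1$. This is a contradiction. The same argument
applies to $y$. Hence there is an integer $k$ so that
\[
 \|A^kx\|\le2M\kappa\sqrt e\quad\text{and}\quad
 \|A^{*k}y\|\le2M\kappa\sqrt e .
\]

By Proposition~\ref{P:divide}, choose $\rho\in\fA_*$ with $\tn\rho\le e$ and
$\tn{\psi-\rho(A^{2k}\,\cdot\,)}\le e/4$. By Theorem~\ref{T:factor}, write
$\rho=[g\otimes h]$ with $\|g\|,\|h\|\le R\sqrt e$. Put $u=A^kg$ and
$v=-A^{*k}h$. Then $\|u\|,\|v\|\le P\sqrt e$, and
\[
 [u\otimes v]=-\rho(A^{2k}\,\cdot\,),\qquad
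 [u\otimes y]=[g\otimes A^{*k}y],\qquad
 [x\otimes v]=-[A^kx\otimes h].
\]
The last two functionals have norm at most $2P\kappa e$. So at
$(x',y')=(x+u,y+v)$, we have $e'\le e/4+4P\kappa e\le e/2$. Consequently
$\sqrt e-\sqrt{e'}\ge\sqrt e/4$ and $e^\alpha-(e')^\alpha\ge e^\alpha/4$.
The first inequality of \eqref{e:order} holds because $2P\le1/(2\kappa)$.
For the second, $H(s,\Lambda)$ and $s\le1/2$ yield
\[
 |q(u,y)|\le\Lambda(2P\kappa e)^{1-s}(NP\sqrt e)^s
 \le\Lambda P\sqrt{2\kappa}\,N^se^\alpha\le\Lambda'e^\alpha/16 .
\]
The same bound holds for $|q(x,v)|$. Finally
$|q(u,v)|\le P^2e\le MP^2e^\alpha\le\Lambda'e^\alpha/8$. Hence
$|q'-q|\le\Lambda'e^\alpha/4$, and $(x',y')$ is strictly below $(x,y)$. This
contradiction establishes \eqref{e:boot}.
\qed

We now show that $\Alg\Lat\fA$ is itself $M$-uniform, so that
Theorem~\ref{T:factor} applies to it. The last step of the proof is the
standard argument of Hadwin and Nordgren \cite{HN}.

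\begin{thm}\label{T:reflexive}
Every $M$-uniform dual algebra is reflexive.
\end{thm}

\Prf
Let $\fB=\Alg\Lat\fA$. For $Y\in\fB$, let $\ell(Y)$ be the least constant
such that $|\ip{Yx,y}|\le\ell(Y)\tn{[x\otimes y]}$ for all $x,y$, where
$[x\otimes y]$ is taken in $\fA_*$. Then
$M^{-1}\|Y\|\le\ell(Y)\le L\|Y\|$.

If $B\in\fA$ and $z\in\bC$, then
$[e^{zB}x\otimes(e^{-zB})^*y]=[x\otimes y]$. So the entire function
$\ip{e^{-zB}Ye^{zB}x,y}$ is bounded, and hence constant. Thus $Y$ commutes
with $\fA$. Next, $\fA_1x$ is convex and weakly compact, and its support
function is $y\mapsto\tn{[x\otimes y]}$. Therefore
\begin{equation}\label{e:local}
 Yx\in\ell(Y)\,\fA_1x\quad\text{for all}\quad x\in\H .
\end{equation}

We claim that $\ell(Y^2)\ge\ell(Y)^2$. Assume that $\ell(Y)=1$, and let
$\kappa>0$. Choose $x,y$ so that $\psi=[x\otimes y]$ has $\tn\psi=1$ and
$\re\ip{Yx,y}>1-\kappa$. Take $\rho$ from Corollary~\ref{C:square}. For
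$t>0$, Theorem~\ref{T:factor} at the point $(x,0)$ provides $x_t,y_t$ with
\[
 [x_t\otimes y_t]=t^2\rho\quad\text{and}\quad\|x_t-x\|\le Rt .
\]
By \eqref{e:local}, there is a $B_t\in\fA_1$ with $Yx_t=B_tx_t$. Then
\[
 |\psi(B_t)-\ip{Yx,y}|=|\ip{(B_t-Y)(x-x_t),y}|\le2MRt\|y\| .
\]
So $\re\psi(B_t)\ge1-\kappa$ for small $t$. Since $Y$ commutes with $B_t$,
we have $Y^2x_t=B_t^2x_t$. Hence
\[
 t^2\ell(Y^2)\ge|\ip{Y^2x_t,y_t}|=t^2|\rho(B_t^2)|\ge t^2(1-6\sqrt\kappa).
\]
Letting $\kappa\to0$ proves the claim.

It follows that $\ell(Y)^{2^k}\le L\|Y^{2^k}\|$ for all $k$. So
$\ell(Y)\le r(Y)$, and thus $\|Y\|\le Mr(Y)$. That is, $\fB$ is an
$M$-uniform dual algebra. Let $\phi\in\fB_*$ annihilate $\fA$. By
Theorem~\ref{T:factor} applied to $\fB$, there are vectors with
$\phi(Y)=\ip{Yx,y}$ for all $Y\in\fB$. Then $y$ is orthogonal to
$\overline{\fA x}$, which contains $\fB x$. So $\phi=0$. As $\fA$ is
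weak-$*$ closed, we conclude that $\fA=\fB$.
\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Kaplansky Density Theorem and hyper-reflexivity}\label{S:hyper}

For a unital algebra $\fA$ and an operator $X$, let
\[
 \beta_\fA(X)=\sup\{\|Q^\perp XQ\| : Q\in\Lat\fA\}.
\]
The algebra is \textit{hyper-reflexive} if $\dist(X,\fA)$ is bounded by a
constant multiple of $\beta_\fA(X)$. We shall deduce this from the
reflexivity of an ultraproduct. The difficulty is that an ultraproduct need
not be weak-$*$ closed, and the closure of an $M$-uniform algebra need not be
$M$-uniform (Example~\ref{E:closed}). Theorem~\ref{T:factor} supplies a
density theorem with a constant. As in \cite[Theorem~5.6]{DLP}, the constant
can then be removed.

Let $\fA^{(k)}\subset\B(\H_k)$ be $M$-uniform dual algebras for $k\in\bN$,
and let $R$ be the constant of Theorem~\ref{T:factor}. Fix a free ultrafilter
on $\bN$. All limits in $k$ are taken along it, and ``for most $k$'' means
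for all $k$ in some member of it. Let $\H$ be the ultraproduct of the spaces
$\H_k$. A bounded sequence $Y_k\in\B(\H_k)$ induces an operator $Y=(Y_k)$ on
$\H$ of norm $\lim\|Y_k\|$. Call such operators \textit{internal}. Let $\fA$
be the algebra of those $A=(A_k)$ with $A_k\in\fA^{(k)}$, and let $\fB$ be
its \wot-closure. Both algebras are commutative.

Since $r(A_k)^n\le\|A_k^n\|\le Mr(A_k)^n$, we have $r(A)=\lim r(A_k)$. So
$\fA$ is $M$-uniform, and $\fA_1$ consists of the operators induced by
sequences from $\fA^{(k)}_1$. Consequently a bounded sequence
$\phi_k\in\fA^{(k)}_*$ induces a functional on $\fA$ whose maximum modulus on
$\fA_1$ is $\lim\tn{\phi_k}$.

Define
\[
 \P_k=\{(x,y)\in\H_k\times\H_k : \|x\|\le R,\ \|y\|\le R,\
 \tn{[x\otimes y]}\le1\},
\]
where $[x\otimes y]$ is taken in $\fA^{(k)}_*$. Let $\P\subset\H\times\H$
consist of the pairs induced by sequences from $\P_k$. For operators on
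$\H_k$ and on $\H$ respectively, put
\[
 p_k(Y)=\sup_{(x,y)\in\P_k}|\ip{Yx,y}|\quad\text{and}\quad
 p(Y)=\sup_{(x,y)\in\P}|\ip{Yx,y}| .
\]
The norm $p_k$ is weak-$*$ lower semicontinuous, and
$M^{-1}\|Y\|\le p_k(Y)\le R^2\|Y\|$. For an internal operator,
$p(Y)=\lim p_k(Y_k)$.

\begin{thm}\label{T:kap}
The algebra $\fB$ is an $M$-uniform dual algebra, and $\fA_1$ is \wot-dense
in $\fB_1$. Moreover $p(Y)=r(Y)$ for all $Y\in\fB$.
\end{thm}

\Prf
Let $\phi$ be a \wot-continuous functional on $\fB$ which is bounded by $1$
on $\fA_1$. As it is a finite sum of vector functionals, its restriction to
$\fA$ is induced by a bounded sequence $\phi_k\in\fA^{(k)}_*$. After
rescaling, we may assume that $\tn{\phi_k}\le1$. By Theorem~\ref{T:factor},
$\phi_k=[x_k\otimes y_k]$ for some $(x_k,y_k)\in\P_k$. So $\phi$ agrees on
$\fA$, and hence on $\fB$, with the vector functional of a pair in $\P$.
Conversely, every such vector functional is bounded by $1$ on $\fA_1$.

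By the bipolar theorem, $\{Y\in\fB : p(Y)\le1\}$ is the \wot-closure of
$\fA_1$. By convexity, it is also the \sot-closure. So this set is closed
under products and is bounded by $M$. Therefore
\[
 r(Y)\le p(Y)\quad\text{and}\quad\|Y\|\le Mp(Y)\quad\text{for}\quad Y\in\fB.
\]

It remains to show that $p\le r$ on $\fB$. Since $p\le R^2\|\cdot\|$, it is
enough to prove that $p(Y^2)\ge1$ when $Y\in\fB$ and $p(Y)=1$. Given
$0<\kappa<1$, choose a \wot-continuous functional $\psi$ with maximum modulus
$1$ on $\fA_1$ and $\re\psi(Y)>1-\kappa$. On $\fA$, it is induced by a
sequence $\psi_k$ with $\tn{\psi_k}=1$. Corollary~\ref{C:square} provides
functionals $\rho_k$, and these are represented by pairs in $\P_k$. The
resulting pair $(x,y)\in\P$ satisfies
\[
 |1-\ip{B^2x,y}|\le6\sqrt\kappa\quad\text{whenever}\quad
 B\in\fA_1\text{ and }\re\psi(B)>1-\kappa .
\]
Take a net in $\fA_1$ converging \sot\ to $Y$. The squares converge \sot\ to
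$Y^2$, and so $p(Y^2)\ge|\ip{Y^2x,y}|\ge1-6\sqrt\kappa$. Now let
$\kappa\to0$.
\qed

\begin{lem}\label{L:almost}
Suppose that $X_k\in\B(\H_k)$ is a bounded sequence with
$\dist(X_k,\fA^{(k)})=1$, and that $X=(X_k)$ belongs to $\fB$. Give
$\fE^{(k)}=\fA^{(k)}+\bC X_k$ the norm $p_k$. Then there are numbers $\ep_k$
with $\lim\ep_k=0$ so that $\fE^{(k)}$ is $(MR^2,\ep_k)$-admissible for most
$k$.
\end{lem}

\Prf
Each $\fE^{(k)}$ is weak-$*$ closed, and its unit ball $\fE^{(k)}_1$ is
weak-$*$ compact and bounded by $M$. Since $|\lambda|\le\|A+\lambda X_k\|$
for $A\in\fA^{(k)}$, the bounded sequences from $\fE^{(k)}$ induce exactly
the operators in $\fE=\fA+\bC X\subset\fB$. As $\fB$ is commutative, the
numbers
\[
 \ep_k=\sup\{\|AB-BA\| : A,B\in\fE^{(k)}_1\}
\]
tend to $0$. This gives condition (1) of Definition~\ref{D:adm}.

Suppose that for most $k$, condition (2) fails for some $\psi_k$ and $A_k$.
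Let $A=(A_k)$, and let $\psi$ be the functional on $\fE$ induced by
$(\psi_k)$. By Theorem~\ref{T:kap}, $|\psi(B)|\le r(B)$ on $\fE$ and
$\psi(A)=r(A)=1$. So Lemma~\ref{L:measure}(i) shows that
$|\psi(B)|\le r(A^8B)=p(A^8B)$ for $B\in\fE$. It follows that
\[
 \lim_k\ \sup\big\{|\psi_k(B)|-p_k(A_k^8B) : B\in\fE^{(k)}_1\big\}=0 .
\]
By \eqref{e:dist}, there are functionals $\rho_k\in\B(\H_k)_*$, each a convex
combination of vector functionals of pairs in $\P_k$, such that
$\psi_k-\rho_k(A_k^8\,\cdot\,)$ tends to $0$ in the norm of $\fE^{(k)}_*$.
Note that $\|\rho_k\|\le R^2$. The induced functional $\rho$ on the internal
operators in $\fB$ satisfies $|\rho(Y)|\le p(Y)=r(Y)$, and
$\rho(A^8B)=\psi(B)$ for $B\in\fE$.

Because (2) fails, for most $k$ there are three elements of
$A_k\F_{\psi_k}A_k$ on whose product $\re\rho_k$ is less than $1/2$. In the
limit, we obtain $D_1,D_2,D_3\in\fE$ with $r(D_i)\le1$ and
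$\re\psi(D_i)\ge1-10^{-3}$ such that the operators $C_i=AD_iA$ satisfy
$\re\rho(C_1C_2C_3)\le1/2$. However \eqref{e:cube} and
Lemma~\ref{L:measure}(ii) show that
$|1-\rho(C_1C_2C_3)|\le5\sqrt{0.002}<1/2$. This is a contradiction.
\qed

We are ready for the distance formula.

\begin{thm}\label{T:hyper}
For each $M\ge1$, there is a constant $C_M$ such that every $M$-uniform dual
algebra $\fA\subset\B(\H)$ satisfies
\[
 \dist(X,\fA)\le C_M\,\beta_\fA(X)\quad\text{for all}\quad X\in\B(\H).
\]
\end{thm}

\Prf
Otherwise there are $M$-uniform dual algebras $\fA^{(k)}$ and operators $X_k$
with $\dist(X_k,\fA^{(k)})=1$ and $\beta_k:=\beta_{\fA^{(k)}}(X_k)\to0$.
After subtracting an element of $\fA^{(k)}$, we may assume that
$\|X_k\|\le2$. Form $\H$, $\fA$, $\fB$ and $X=(X_k)$ as above.

We first show that $X\in\Alg\Lat\fA$. Suppose that $x=(x_k)$ and $y=(y_k)$
satisfy $y\perp\fA x$. Then $\lim\tn{[x_k\otimes y_k]}=0$. By
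Theorem~\ref{T:factor}, we can change the representing sequences, without
changing $x$ or $y$, so that $y_k\perp\fA^{(k)}x_k$. Then
$|\ip{X_kx_k,y_k}|\le\beta_k\|x_k\|\,\|y_k\|$; whence $\ip{Xx,y}=0$ as
required. Since $\fB$ is reflexive by Theorems~\ref{T:kap} and
\ref{T:reflexive}, it follows that $X\in\fB$.

So Lemma~\ref{L:almost} applies. Define $\phi_k\in\fE^{(k)}_*$ by
$\phi_k(A+\lambda X_k)=\lambda$ for $A\in\fA^{(k)}$. This functional is
weak-$*$ continuous because its kernel is weak-$*$ closed, and
$\tn{\phi_k}\le M$. Apply Proposition~\ref{P:open} to $\fE^{(k)}$ with
$x_0=y_0=0$. For most $k$, we obtain uniformly bounded vectors $u_k,v_k$ such
that $\phi_k-[u_k\otimes v_k]$ tends to $0$ in the norm of $\fE^{(k)}_*$. The
vectors $u=(u_k)$ and $v=(v_k)$ then satisfy $v\perp\fA u$ and
$\ip{Xu,v}=1$. This contradicts the previous paragraph.
\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
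\section{Functional calculi and examples}\label{S:examples}

We return to the problem which motivated this work. For an open set
$\Omega\subset\bC^n$, the algebra $H^\infty(\Omega)$ carries the weak-$*$
topology inherited from $L^\infty(\Omega)$.

\begin{cor}\label{C:calculus}
Let $\Phi:H^\infty(\Omega)\to\B(\H)$ be a unital weak-$*$ continuous
homomorphism which is bounded below. Then its range is hyper-reflexive, with
a constant depending only on $\|\Phi\|$. Moreover every weak-$*$ continuous
functional on $H^\infty(\Omega)$ has the form $f\mapsto\ip{\Phi(f)x,y}$.
\end{cor}

\Prf
The range is weak-$*$ closed, and $\Phi$ is a weak-$*$ homeomorphism onto it,
by the Krein--\v{S}mulian Theorem. Applying the lower bound to the powers of
$f$ shows that $r(\Phi(f))=\|f\|_\infty$. So the range is $\|\Phi\|$-uniform,
and Theorems~\ref{T:factor} and \ref{T:hyper} apply.
\qed

Now let $\Omega$ be the polydisk or the ball. An \textit{$H^\infty(\Omega)$
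functional calculus} for a commuting tuple $T=(T_1,\dots,T_n)$ is a unital
weak-$*$ continuous homomorphism $\Phi$ with $\Phi(z_i)=T_i$. The polynomials
are weak-$*$ dense in $H^\infty(\Omega)$. So when $\Phi$ is bounded below,
its range is the dual algebra generated by $T$. A subset of $\Omega$ is
\textit{dominating} if every $f\in H^\infty(\Omega)$ has the same supremum
there as on $\Omega$.

\begin{cor}\label{C:tuples}
Let $T$ be a commuting $n$-tuple with an $H^\infty$ functional calculus
$\Phi$ on the polydisk or the ball $\Omega$.
\begin{enumerate}
\item[i)] If $\Phi$ is isometric, then the dual algebra generated by $T$ has
property $\bA_1$ and is hyper-reflexive with an absolute constant. In
particular, every contraction of class $\bA$ is hyper-reflexive.
\item[ii)] If the Taylor spectrum of $T$ meets $\Omega$ in a dominating set,
then the same holds with a constant depending only on $\|\Phi\|$.
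\end{enumerate}
\end{cor}

\Prf
Part (i) is immediate. For (ii), let $\lambda\in\Omega$ lie in the Taylor
spectrum, and let $f\in H^\infty(\Omega)$. Then
$f-f(\lambda)=\sum(z_i-\lambda_i)f_i$ for some $f_i\in H^\infty(\Omega)$.
This is elementary for the polydisk; for the ball, see
\cite[Section~6.6]{Ru}. If $\Phi(f)-f(\lambda)I$ were invertible, we would
obtain $\sum(T_i-\lambda_i)S_i=I$ with each $S_i$ in the commutant of $T$.
Then the Koszul complex of $T-\lambda$ would be exact \cite{Ta}, contrary to
the choice of $\lambda$. Hence $|f(\lambda)|\le\|\Phi(f)\|$, and so $\Phi$ is
bounded below.
\qed

The hypothesis on the spectral radius has to be imposed on the weak-$*$
closed algebra. It is not enough to impose it on a dense subalgebra.

\begin{eg}\label{E:closed}
Let $(\lambda_j)$ be a Blaschke sequence in $\bD\setminus\{0\}$ which
clusters at every point of the circle, and let $b$ be its Blaschke product.
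Let $J$ be the $2\times2$ nilpotent Jordan block, and set
$T=J\oplus\operatorname{diag}(\lambda_j)$. Then
$\|f(T)\|=\|f\|_\infty=r(f(T))$ for every polynomial $f$. The dual algebra
$\fA$ generated by $T$ contains $(bf)(T)=(bf)(J)\oplus0$. Since $b(0)\ne0$,
it contains $J\oplus0$ and $I_2\oplus0$. So $\fA$ is not $M$-uniform for any
$M$, and each of its invariant subspaces splits as a direct sum. Therefore
$\operatorname{diag}(1,0)\oplus0$ lies in $\Alg\Lat\fA$. As this operator
does not commute with $T$, the algebra is not reflexive.
\end{eg}

\begin{ques}
Our constant $R$ is explicit but very large, and the proof of
Theorem~\ref{T:hyper} gives no value for $C_M$. For the class $\bA$,
Bercovici \cite{Ber88} obtains property $\bA_1(1)$. Does every $1$-uniform
dual algebra have this property? What is a reasonable bound for $C_1$?
\end{ques}

\begin{ques}
The proof of Lemma~\ref{L:gauss} depends on the geometry of Hilbert space.
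Does Theorem~\ref{T:reflexive} remain valid on a reflexive Banach space?
\end{ques}

\end{document}
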